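\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\COne}{\ensuremath{\mathcal{C}_1}}
\newcommand{\CTwo}{\ensuremath{\mathcal{C}_2}}
\newcommand{\DG}{\textsc{Dominated-Greedy}}
\newcommand{\BW}{\textsc{Bitwise}}

\begin{document}

\title{A Cubic Drift Theorem for Balanced Allocations\\ and the Optimal Bound for the Carpool Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Balls arrive one at a time, and each must be placed immediately in one of two offered bins out of $n$. An oblivious adversary chooses both the pairs and the weights, which are at most one. The \emph{gap} is the largest difference between the load of a bin and half of the weight offered to it. For unit weights, this is the edge orientation form of the \emph{carpool problem} of Fagin and Williams.

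Ajtai, Aspnes, Naor, Rabani, Schulman and Waarts (SODA 1995) proved that every randomized process has gap $\Omega((\log n)^{1/3})$ on some input. The best upper bound, due to Kulkarni, Reis and Rothvoss (STOC 2024), has a square root in place of the cube root.

We prove that the cube root is correct. We give a process under which every bin, at every time, deviates by more than $z$ with probability at most $2e^{-\Omega(z^3)}$. Hence the optimal expected gap is $\Theta((\log n)^{1/3})$ at a given time, and $\Theta(\min\{n,(\log T)^{1/3}\})$ for the maximum over $T$ steps. The tail bound extends to the general carpool problem and to the online rounding of any fractional allocation. The proof rests on a drift theorem for sets of bins, which turns Gaussian tails into cubic ones. The process is not computationally efficient.
\end{abstract}

\section{Introduction}

We consider the allocation of balls (jobs) to $n$ bins (servers) when each ball may use only a few of the bins. If every ball is offered two uniformly random bins and takes the less loaded one, then the maximum load exceeds the average by $O(\log\log n)$ with high probability, however many balls there are~\cite{ABKU99,BCSV06}.

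In \emph{graphical} allocation, the offered pair is a random edge of a fixed graph~\cite{KP06,PTW15,BF22}. Peres, Talwar and Wieder~\cite{PTW15} analyzed this setting with a drift inequality for the hyperbolic cosine potential. Los and Sauerwald~\cite{LS23} sharpened the inequality and obtained a gap of $O(\log n/\phi)$ for randomly weighted balls on regular graphs of conductance $\phi$. Among their open directions is to let an adversary choose the weights.

Here the adversary chooses the pairs as well as the weights. The average load is then no longer a meaningful target, because some bins may never be offered. The natural target for a bin is its \emph{fair share}, which is half of the total weight offered to it.

This model goes back to the \emph{carpool problem} of Fagin and Williams~\cite{FW83}. Each day some of $n$ people travel together and one of them drives. A person's fair share of a trip with $d$ travellers is $1/d$. Ajtai, Aspnes, Naor, Rabani, Schulman and Waarts~\cite{AANRSW98} reduced the problem to trips with two travellers. That case is known as \emph{online edge orientation}: edges must be oriented on arrival so that every vertex has nearly equal in-degree and out-degree. They showed that the optimal deterministic gap is $\Theta(n)$. For randomized processes against an oblivious adversary, they proved that the optimal expected gap lies between $\Omega((\log n)^{1/3})$ and $O(\sqrt{n\log n})$.

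Restricted inputs have been studied in several works. Uniformly random pairs give a gap of $\Theta(\log\log n)$~\cite{AANRSW98}, and Altschuler and Tikhomirov~\cite{AT26} treat uniformly random sets of any given size in the related two-coloring problem. Fiat, Karlin, Koutsoupias, Mathieu and Zach~\cite{FKKMZ16} consider graphs of bounded degree. For random edges of an arbitrary graph, Gupta, Krishnaswamy, Kumar and Singla~\cite{GKKS20} obtained a polylogarithmic gap by combining the $(1+\beta)$-process with expander decompositions.

For adversarial inputs, progress has come from online vector balancing. Alweiss, Liu and Sawhney~\cite{ALS21} achieved a gap of $O(\log(nT))$ over $T$ steps. Kulkarni, Reis and Rothvoss~\cite{KRR24} kept the discrepancy vector $O(1)$-subgaussian. This gives $O(\sqrt{\log n})$ at a given time and $O(\sqrt{\log T})$ over $T$ steps, and Aden-Ali~\cite{A26} recently attained the optimal vector balancing bound in linear time. For general unit vectors, $\sqrt{\log T}$ cannot be improved even in dimension two~\cite{KRR24}. To the best of our knowledge, it has remained open whether the exponent for the carpool problem is $1/3$, $1/2$, or a number in between.

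\subsection{Our Results}

We show that the exponent is $1/3$. Our upper bound holds in the following general setting, defined formally in Section~\ref{sec:notation}. Round $t$ offers a weight $w^t\in(0,1]$ and a vector of shares $p^t\in[0,1]^n$ with an integer sum. The process selects that many distinct bins from the support of $p^t$, and each of them receives a ball of weight $w^t$. The \emph{normalized load} $y_i^t$ is the load of bin $i$ minus its fair share $\sum_{s\le t}w^sp_i^s$.

\begin{thm}[Main Theorem]\label{thm:main}
There is a randomized online process with the following properties for every fixed input, every round $t$ and every bin $i$. With $\kappa:=502$,
\[
\E\Big[\exp\big((|y_i^t|/\kappa)^3\big)\Big]\le 2 .
\]
Moreover, $|y_i^t|\le 44(n+1)+1$ always holds, and bin $i$ is selected in round $t$ with probability exactly $p_i^t$.
\end{thm}

The process does not need to know the length of the input. We obtain the following consequences.
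\begin{itemize}\itemsep0pt
\item For edge orientation and for the carpool problem, the optimal expected gap at a given time is $\Theta((\log n)^{1/3})$ (Corollary~\ref{cor:tight}). This matches the lower bound of~\cite{AANRSW98}, and it holds with adversarial weights.
\item For edge orientation, the optimal expected maximum of the gap over $T$ steps is $\Theta(\min\{n,(\log T)^{1/3}\})$, for all $n,T\ge2$ (Corollary~\ref{cor:tight}).
\item Every online fractional allocation can be rounded online so that, at any given time, all loads are within $O((\log n)^{1/3})$ of their fractional values with high probability (Corollary~\ref{cor:upper} and Remark~\ref{rem:fractional}).
\item Vectors of the form $w\cdot(\pm e_u\pm e_v)$ with $w\le 1$ can be signed online with discrepancy $O((\log T)^{1/3})$ (Corollary~\ref{cor:signed}).
\end{itemize}
These results determine what an online process can achieve, and we make no claim about running time. Our process keeps track of the entire distribution of its own state, which can have exponential size.

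\paragraph{Techniques and their origins.}
The proof combines two properties of a process. The first is that it behaves greedily whenever the two offered bins differ by more than a constant. The second is that its normalized load vector is subgaussian.

The drift theorem (Theorem~\ref{thm:drift}) shows that these two properties together give cubic tails. It uses a concave threshold for the total load of a set of bins. Concave thresholds of this kind underlie the deterministic $O(n)$ bound for the greedy rule~\cite{AANRSW98,CNPTW11}. The new point is an inequality that holds in expectation for each \emph{fixed} set, and so avoids a union bound over sets.

We then show that one process can have both properties. For this we maintain domination by a Gaussian in the convex order. The operation we apply to convex functions is modeled on Banaszczyk's operation on convex bodies~\cite{B98}, which was brought to the online setting in~\cite{KRR24}. Passing from such an operation to a random signing by duality is as in~\cite{DGLN19,KRR24}, and the convex order appears in recent work on vector balancing by Ercan~\cite{E26}. The new point here is that the greedy moves can be made compulsory at no cost. The final reduction from shares to pairs is the standard rounding of one binary digit at a time~\cite{LSV86,AANRSW98}.

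\paragraph{Organization.}
Section~\ref{sec:notation} defines the settings, the processes and the two conditions. Section~\ref{sec:drift} states the drift theorem, and Section~\ref{sec:proof} proves it. Section~\ref{sec:tools} shows that its two conditions can be met together. Section~\ref{sec:applications} derives Theorem~\ref{thm:main} and its consequences. Section~\ref{sec:lower} contains the matching lower bounds, and Section~\ref{sec:conclusion} lists open problems.

\section{Notation, Settings and Processes}\label{sec:notation}

\subsection{Notation}

The bins are $[n]:=\{1,\dots,n\}$ with $n\ge2$, and $e_i$ is the $i$-th unit vector. For $y\in\R^n$ and $S\subseteq[n]$ we write $y(S):=\sum_{i\in S}y_i$. We also write $a_+:=\max\{a,0\}$. Logarithms are natural.

In each setting below, $y^t\in\R^n$ is the vector of normalized loads after $t$ steps or rounds, with $y^0=0$. It is indexed by bins and is not sorted. We define
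\[
\Gap(t):=\max_{i\in[n]}|y_i^t| .
\]
The adversary is \emph{oblivious}: it knows the process, but it fixes the whole input before the process makes any random choice. The process is \emph{online}: each decision depends only on the input so far and on its own random choices.

Throughout, $Z$ is a vector of $n$ independent Gaussians with mean $0$ and variance $32$. A finitely supported random vector $y\in\R^n$ is \emph{dominated} if
\[
\E[V(y)]\le\E[V(Z)]\qquad\text{for every convex Lipschitz function }V:\R^n\to\R .
\]

\subsection{Settings}

Our most general setting is the following.

\begin{framed}\noindent
\underline{\textsc{Shares} Setting}\\
\textsf{Input of round $t\ge1$:} A weight $w^t\in(0,1]$ and a vector $p^t\in[0,1]^n$ with an integer sum.\\
\textsf{Decision:} A vector $a^t\in\{0,1\}^n$ with the same sum as $p^t$, such that $a^t_i=0$ whenever $p^t_i=0$.\\
\textsf{Update:} $y^t:=y^{t-1}+w^t\cdot(a^t-p^t)$.
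\end{framed}

The carpool problem is the case where $w^t=1$ and $p^t$ is the uniform distribution on a set of bins. The \textsc{Pairs} setting is the case $p^t=\frac12(e_u+e_v)$ with $u\ne v$, and arbitrary weights. \textsc{Pairs} with unit weights is edge orientation, where $2y_i^t$ is the in-degree of $i$ minus its out-degree.

Most of the work takes place in a normalized form of \textsc{Pairs}, in which all weights are comparable.

\begin{framed}\noindent
\underline{\textsc{Orientation} Setting}\\
\textsf{Input of step $t\ge1$:} Distinct bins $u,v$ and a size $w\in[\frac12,1]$.\\
\textsf{Decision:} A sign $\sigma\in\{-1,+1\}$.\\
\textsf{Update:} $y^t:=y^{t-1}+\sigma w\cdot(e_u-e_v)$.
\end{framed}

Fix a tolerance $G\ge0$. For a state $y$ and a pair $(u,v)$, we define the \emph{$G$-admissible} signs as follows. If $y_u-y_v>G$, only $-1$ is admissible. If $y_v-y_u>G$, only $+1$ is admissible. Otherwise both signs are admissible.

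\subsection{Processes}

Given the input so far, the state $y^{t-1}$ of a process in the \textsc{Orientation} setting has a distribution $\mu^{t-1}$ supported on at most $2^{t-1}$ points. A \emph{rule} for step $t$ assigns to each of these points a probability of choosing the sign $+1$. The rule is \emph{admissible} if it only ever chooses $18$-admissible signs.

\begin{framed}\noindent
\underline{\DG{} Process}\\
\textsf{Iteration:} At step $t\ge1$, compute $\mu^{t-1}$ from the previous inputs. Take the lexicographically first admissible rule under which $y^t$ is dominated. Choose the sign by applying this rule to the actual state $y^{t-1}$.
\end{framed}

Lemma~\ref{lem:rule} shows that the set of such rules is nonempty and compact, so the process is well defined. The process for the \textsc{Shares} setting runs several copies of \DG{}, and is given in Section~\ref{sec:shares}.

\paragraph{Conditions on Processes.}
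The drift theorem applies to any process in the \textsc{Orientation} setting that satisfies the following two conditions on the given input.
\begin{itemize}\itemsep0pt
\item \textbf{Condition \COne{} with tolerance $G$:} Every sign chosen by the process is $G$-admissible.
\item \textbf{Condition \CTwo{} with variance $s^2$:} For all $t\ge0$, $S\subseteq[n]$ and $\lambda\in\R$,
\[
\E\big[e^{\lambda y^t(S)}\big]\le e^{\lambda^2s^2|S|/2}.
\]
\end{itemize}

\section{The Cubic Drift Theorem (Theorem~\ref{thm:drift})}\label{sec:drift}

The drift theorems of~\cite{PTW15,LS23} assume that, in every step, the ball is biased away from the heaviest bins. They conclude that $\sum_i\cosh(\gamma y_i^t)$ has small expectation for a suitable $\gamma>0$, which gives exponential tails. With adversarial pairs there is no such bias, since the adversary may offer two heavy bins. Our theorem replaces this assumption by Conditions \COne{} and \CTwo{}.

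\begin{thm}[Drift Theorem]\label{thm:drift}
Consider a fixed input in the \textsc{Orientation} setting and a process satisfying Condition \COne{} with tolerance $G$. Let $D:=G/2+2$.
\begin{enumerate}\itemsep0pt
\item[(i)] For every step $t$, we always have $\Gap(t)\le2D(n+1)$.
\item[(ii)] If the process also satisfies Condition \CTwo{} with variance $s^2$, then for every step $t$, every bin $i$ and every integer $k\ge\max\{2,3s^2/D\}$,
\[
\Pr\big[|y_i^t|>2Dk\big]\le2\exp\left(-\frac{D^2k^3}{2s^2}\right).
\]
\end{enumerate}
\end{thm}

The two conditions play different roles.
\begin{itemize}\itemsep0pt
\item Condition \COne{} makes it impossible to raise one bin to height $k$ without the help of about $k$ other bins of comparable height. It is not enough by itself: the deterministic greedy rule satisfies it and can be driven to a gap of $\Omega(n)$.
\item Condition \CTwo{} says that a given set of $k$ bins has total normalized load $\Omega(k^2)$ with probability $e^{-\Omega(k^3)}$. Applied to a single bin, it gives only $e^{-\Omega(k^2)}$.
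\item The helping bins are not known in advance. A union bound over all $\binom nk$ sets would require $k^3\gtrsim k\log n$, and would give $\sqrt{\log n}$ again. The drift inequality below is what removes this union bound.
\end{itemize}

Fix an integer $k\ge2$, and define
\[
f(j):=D\cdot j\cdot(2k-j),\qquad
\varphi(a):=\begin{cases}e^{3a}&\text{if }a>0,\\0&\text{if }a\le0.\end{cases}
\]
For a set $S$ with $|S|\le k$, define its \emph{excess} and its \emph{potential} by
\[
X_S(y):=y(S)-f(|S|),\qquad \Phi_S(y):=\varphi\big(X_S(y)\big).
\]
Note that $\Phi_\emptyset=0$. The key lemma is a deterministic statement about a single step.

\begin{lem}[Key Lemma]\label{lem:key}
Let $y'=y+\sigma w(e_u-e_v)$, where $w\in[\frac12,1]$ and $\sigma$ is $G$-admissible. Let $S$ be a set with $1\le|S|<k$. If $S$ contains both or neither of $u$ and $v$, then $\Phi_S(y')=\Phi_S(y)$. Otherwise, write $\{u,v\}=\{i,o\}$ with $i\in S$ and $o\notin S$. Then
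\[
\Phi_S(y')\le\frac14\Big(\Phi_S(y)+\Phi_{S\cup\{o\}}(y)+\Phi_{S\setminus\{i\}}(y)\Big).
\]
\end{lem}

\section{Proof of the Drift Theorem (Theorem~\ref{thm:drift})}\label{sec:proof}

The argument has three steps.
\begin{enumerate}\itemsep0pt
\item If the offered bin inside $S$ is much heavier than the one outside, then load must leave $S$, and $\Phi_S$ drops by a constant factor.
\item Otherwise, by the concavity of $f$, one of the sets $S\cup\{o\}$ and $S\setminus\{i\}$ already had a larger excess than $S$ can have after the step.
\item The coefficients in Lemma~\ref{lem:key} sum to less than one. So the expected potential of a small set never exceeds a bound that holds for the sets of size exactly $k$, and Condition \CTwo{} supplies such a bound.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
If $S$ contains both or neither of $u$ and $v$, then $y'(S)=y(S)$. For the remaining case, we use that
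\begin{equation}\label{eq:phi}
a'\le a-\tfrac12\quad\Longrightarrow\quad\varphi(a')\le\tfrac14\varphi(a).
\end{equation}
This is trivial if $a'\le0$. If $a'>0$, it follows from $e^{-3/2}<\frac14$.

\textbf{Case 1 [$y_i-y_o>G$]:} The only admissible sign lowers bin $i$ by $w\ge\frac12$. Hence $X_S(y')\le X_S(y)-\frac12$, and \eqref{eq:phi} gives $\Phi_S(y')\le\frac14\Phi_S(y)$.

\textbf{Case 2 [$y_i-y_o\le G$]:} Since $f(j+1)+f(j-1)=2f(j)-2D$, we have
\[
X_{S\cup\{o\}}(y)+X_{S\setminus\{i\}}(y)=2X_S(y)+(y_o-y_i)+2D\ge2X_S(y)+4 .
\]
So one of the two sets on the left, call it $S'$, satisfies $X_{S'}(y)\ge X_S(y)+2$. For either sign we have $X_S(y')\le X_S(y)+1$. Therefore $X_S(y')\le X_{S'}(y)-1$, and \eqref{eq:phi} gives $\Phi_S(y')\le\frac14\Phi_{S'}(y)$.

All potentials are non-negative, so both cases imply the claimed inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drift}]
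Both conditions are preserved when $y^t$ is replaced by $-y^t$. It therefore suffices to bound the upper tail of $y_i^t$.

Suppose that $\delta\ge0$ satisfies
\begin{equation}\label{eq:boundary}
\E[\Phi_S(y^t)]\le\delta\qquad\text{for all $t\ge0$ and all $S\subseteq[n]$ with $|S|=k$}.
\end{equation}
We claim that the same bound holds for all sets with $|S|\le k$, and prove this by induction on $t$. At $t=0$ all potentials vanish, because $f\ge0$ on $[0,k]$.

For the induction step, the empty set is trivial, and sets of size $k$ are covered by~\eqref{eq:boundary}. Let $1\le|S|<k$. The input is fixed, so the pair offered in step $t+1$ is not random. If it does not have exactly one bin in $S$, then $\Phi_S$ does not change. Otherwise, the three sets in Lemma~\ref{lem:key} are fixed sets of size at most $k$. Taking expectations there gives $\E[\Phi_S(y^{t+1})]\le\frac34\delta$. This proves the claim.

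Since $f(1)<2Dk$ and $\varphi\ge1$ on $(0,\infty)$, we conclude that
\begin{equation}\label{eq:single}
\Pr[y_i^t>2Dk]\le\E[\Phi_{\{i\}}(y^t)]\le\delta .
\end{equation}

For (i), take $k:=n+1$. There are no sets of size $k$, so \eqref{eq:boundary} holds with $\delta=0$.

For (ii), let $\lambda:=Dk/s^2$. By assumption $\lambda\ge3$, so $\varphi(a)\le e^{\lambda a}$ for every real $a$. If $|S|=k$, then $f(k)=Dk^2$, and Condition \CTwo{} gives
\[
\E[\Phi_S(y^t)]\le\E\big[e^{\lambda(y^t(S)-Dk^2)}\big]
\le\exp\left(\frac{\lambda^2s^2k}{2}-\lambda Dk^2\right)
=\exp\left(-\frac{D^2k^3}{2s^2}\right).
\]
Using this value of $\delta$ in \eqref{eq:single} completes the proof.
\end{proof}

\section{Tools for Verifying the Drift Preconditions}\label{sec:tools}

We now show that \DG{} is well defined and satisfies both conditions. The plan is to fix a convex test function $V$ and bound its value after the best admissible sign by another convex function with no larger Gaussian expectation. We begin in one dimension.

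\begin{lem}\label{lem:oned}
Let $h:\R\to\R$ be convex and Lipschitz, and let $w\in[\frac12,1]$. Define
\[
h_1(a):=\min_{|r|\le w}h(a+r),\qquad
h_2:=\min_{|m|\le9}\max\{h(m-w),h(m+w)\},
\]
and $\hat h(a):=\max\{h_1(a),h_2\}$. Then the following hold.
\begin{enumerate}\itemsep0pt
\item[(i)] For every $a\in\R$, either $a\ge-9$ and $h(a-w)\le\hat h(a)$, or $a\le9$ and $h(a+w)\le\hat h(a)$.
\item[(ii)] If $A$ is Gaussian with mean $0$ and variance $16$, then $\E[\hat h(A)]\le\E[h(A)]$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $m\in[-9,9]$ attain the minimum in $h_2$, and let $b\in[a-w,a+w]$ satisfy $h(b)=h_1(a)$. If $a\ge m$, then $a\ge-9$ and $m-w\le a-w\le b$. By convexity,
\[
h(a-w)\le\max\{h(m-w),h(b)\}\le\hat h(a).
\]
If $a\le m$, then $a\le9$ and $b\le a+w\le m+w$, so in the same way $h(a+w)\le\hat h(a)$.

(ii) Let $\Delta(m):=h(m+w)-h(m-w)$. The statement is unchanged when $h(a)$ is replaced by $h(-a)$, so we may assume that $\Delta(0)\ge0$. We choose a point $m\in[-9,0]$ as follows.
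\begin{itemize}\itemsep0pt
\item \textbf{Case A:} If $\Delta$ has a zero in $[-9,0]$, let $m$ be such a zero.
\item \textbf{Case B:} Otherwise $\Delta>0$ on $[-9,0]$ by continuity, and we let $m:=-9$.
\end{itemize}
In both cases $\Delta(m)\ge0$, so $h_2\le h(m+w)$. After adding a constant to $h$, we may assume that $h(m+w)=0$. Thus $\hat h(a)\le\max\{h_1(a),0\}$ for all $a$.

Let $R$ be the right derivative of $h$ at $m+w$. By convexity, $R\ge\Delta(m)/(2w)\ge0$, and
\begin{equation}\label{eq:tangent}
h(a)\ge R\cdot(a-m-w)\qquad\text{for all }a\in\R.
\end{equation}
If $a\ge m+2w$, then $h(a-w)\ge0$, and $h$ has slope at least $R$ on $[a-w,a]$. For such $a$,
\[
\hat h(a)\le h(a-w)\le h(a)-Rw .
\]
For every other $a$, we use $h_1(a)\le h(a)$ to get $\hat h(a)\le h(a)+(-h(a))_+$. Together these bounds give
\begin{equation}\label{eq:gainloss}
\E[\hat h(A)]-\E[h(A)]\le\E[(-h(A))_+]-Rw\cdot\Pr[A\ge m+2w].
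\end{equation}
It remains to show that the right side is at most zero. The density of $A$ is at most $1/(4\sqrt{2\pi})<0.1$.

\textbf{Case A [$\Delta(m)=0$]:} Here $h(m-w)=h(m+w)=0$, so convexity gives $h\ge0$ outside $[m-w,m+w]$. By~\eqref{eq:tangent} and $w\le1$,
\[
\E[(-h(A))_+]\le0.1\cdot R\int_{m-w}^{m+w}(m+w-a)\,da=0.2\,Rw^2\le0.2\,Rw .
\]
Since $m\le0$, we also have $\Pr[A\ge m+2w]\ge\Pr[A\ge2]\ge\frac12-2\cdot0.1=0.3$. So the right side of~\eqref{eq:gainloss} is at most zero.

\textbf{Case B [$m=-9$]:} Here $m+w\le-8$. By~\eqref{eq:tangent} and the symmetry of $A$,
\[
\E[(-h(A))_+]\le R\cdot\E[(A-8)_+]\le R\cdot\E[A\cdot\mathbf 1_{A>8}]
=R\cdot\frac{4e^{-2}}{\sqrt{2\pi}}\le\frac R4 .
\]
Since $m+2w<0$ and $w\ge\frac12$, we have $Rw\cdot\Pr[A\ge m+2w]\ge R/4$. Again the right side of~\eqref{eq:gainloss} is at most zero.
\end{proof}

The restriction $|m|\le9$ in the definition of $h_2$ is what makes the greedy moves compulsory. We now apply the lemma on every line parallel to $e_u-e_v$.

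\begin{lem}\label{lem:majorant}
Let $u\ne v$, let $w\in[\frac12,1]$, and let $V:\R^n\to\R$ be convex and Lipschitz. There is a convex Lipschitz function $W:\R^n\to\R$ such that:
\begin{enumerate}\itemsep0pt
\item[(i)] For every $y\in\R^n$, some $18$-admissible sign $\sigma$ satisfies $V(y+\sigma w(e_u-e_v))\le W(y)$.
\item[(ii)] $\E[W(Z)]\le\E[V(Z)]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d:=e_u-e_v$. Write each $y\in\R^n$ as $y=y^\perp+a(y)\,d$, where $a(y):=(y_u-y_v)/2$ and $y^\perp$ is orthogonal to $d$. Define
\[
W_1(y):=\min_{|r|\le w}V(y+rd),\qquad
W_2(y):=\min_{|m|\le9}\ \max_{\tau\in\{-1,1\}}V\big(y^\perp+(m+\tau w)d\big),
\]
and $W:=\max\{W_1,W_2\}$. The map $y\mapsto y^\perp$ is linear. So each of $W_1$ and $W_2$ is obtained from a jointly convex function by minimizing one variable over an interval. Both are therefore convex, and both inherit the Lipschitz property from $V$. The same holds for $W$.

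For fixed $y^\perp$, let $h(a):=V(y^\perp+ad)$. Then $W(y^\perp+ad)=\hat h(a)$, in the notation of Lemma~\ref{lem:oned}. The sign $-1$ is $18$-admissible exactly when $a(y)\ge-9$, and the sign $+1$ is $18$-admissible exactly when $a(y)\le9$. So (i) follows from Lemma~\ref{lem:oned}(i).

The variable $a(Z)$ is Gaussian with variance $(32+32)/4=16$, and it is independent of $Z^\perp$. So (ii) follows from Lemma~\ref{lem:oned}(ii) by conditioning on $Z^\perp$.
\end{proof}

The sign in Lemma~\ref{lem:majorant} depends on the test function. A minimax argument gives one randomized rule that works for all test functions.

\begin{lem}\label{lem:rule}
Let $y$ be a dominated random vector, and fix $u\ne v$ and $w\in[\frac12,1]$. The set of admissible rules under which $y':=y+\sigma w(e_u-e_v)$ is dominated is nonempty and compact.
\end{lem}

\begin{proof}
The admissible rules form a nonempty polytope $\mathcal Q$, with one coordinate for each point in the support of $y$. For $q\in\mathcal Q$ and a convex Lipschitz function $V$, let
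\[
F(q,V):=\E_q[V(y')]-\E[V(Z)],
\]
where $\E_q$ is the expectation when the sign is drawn using the rule $q$. The function $F$ is affine in $q$ and linear in $V$. The set in the statement is the intersection over all $V$ of the closed sets $\{q\in\mathcal Q:F(q,V)\le0\}$, so it is compact.

Suppose that it is empty. By compactness, there are finitely many functions $V_1,\dots,V_\ell$ with
\[
\min_{q\in\mathcal Q}\ \max_{j\le\ell}F(q,V_j)>0 .
\]
By von Neumann's minimax theorem, some convex combination $V$ of $V_1,\dots,V_\ell$ satisfies $F(q,V)>0$ for all $q\in\mathcal Q$. This $V$ is convex and Lipschitz.

Let $W$ be the function given by Lemma~\ref{lem:majorant} for $V$. Let $q$ be the rule that chooses, at each point of the support, the sign from part~(i) of that lemma. Then $q\in\mathcal Q$, and
\[
\E_q[V(y')]\le\E[W(y)]\le\E[W(Z)]\le\E[V(Z)],
\]
where the middle inequality holds because $y$ is dominated. Hence $F(q,V)\le0$, a contradiction.
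\end{proof}

\begin{pro}\label{pro:conditions}
The \DG{} process is well defined. On every fixed input, it satisfies Condition \COne{} with tolerance $18$ and Condition \CTwo{} with variance $32$. Moreover, every sign it chooses has expectation zero.
\end{pro}

\begin{proof}
The initial state $y^0=0$ is dominated by Jensen's inequality. By Lemma~\ref{lem:rule} and induction, the required rule exists at every step and every $y^t$ is dominated. The rule for step $t$ depends only on the first $t$ inputs, so the process is online. Condition \COne{} holds by definition.

For Condition \CTwo{}, fix $t$, $S$ and $\lambda$, and consider the convex function $g(y):=e^{\lambda y(S)}$. Let $V$ be the maximum of the tangent planes of $g$ at the finitely many points in the support of $y^t$. Then $V$ is convex and Lipschitz, $V\le g$ everywhere, and $V=g$ on this support. Therefore
\[
\E[g(y^t)]=\E[V(y^t)]\le\E[V(Z)]\le\E[g(Z)]=e^{32\lambda^2|S|/2}.
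\]
Finally, the test functions $V(y)=\pm y_i$ give $\E[y^t]=0$ for all $t$. Taking differences shows that each sign has expectation zero.
\end{proof}

\section{Applications}\label{sec:applications}

We first apply the drift theorem to \DG{}. We then remove the restrictions on the weights and on the number of offered bins.

\subsection{Edge Orientation}

\begin{thm}\label{thm:orientation}
Consider \DG{} on any fixed input in the \textsc{Orientation} setting. For every step $t$, every bin $i$ and every integer $k\ge9$,
\[
\Pr\big[|y_i^t|>22k\big]\le2e^{-k^3}.
\]
Moreover, $\E[\exp((|y_i^t|/250)^3)]\le2$, and $\Gap(t)\le22(n+1)$ always holds.
\end{thm}

\begin{proof}
By Proposition~\ref{pro:conditions}, Theorem~\ref{thm:drift} applies with $G=18$, $D=11$ and $s^2=32$. We have $3s^2/D<9$ and $D^2/(2s^2)>1$. This gives the tail bound and the bound on $\Gap(t)$.

For the moment bound, split according to whether $|y_i^t|\le198$, or $22k<|y_i^t|\le22(k+1)$ for some $k\ge9$. For such $k$ we have $22(k+1)/250\le k/10$. Hence
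\[
\E\big[\exp((|y_i^t|/250)^3)\big]\le e^{(198/250)^3}+\sum_{k\ge9}2e^{-0.999k^3}<1.65+0.01<2 .\qedhere
\]
\end{proof}

\subsection{Arbitrary Weights and Shares}\label{sec:shares}

The process below uses a separate copy $\mathcal B_{j,r}$ of \DG{} for each pair of integers $j\ge1$ and $r\ge0$. The copies use independent randomness. The index $j$ refers to a binary digit of the shares, and $r$ refers to the scale of the weight.

\begin{framed}\noindent
\underline{\BW{} Process}\\
\textsf{Iteration:} In round $t\ge1$, let $r\ge0$ be the integer with $2^rw^t\in(\frac12,1]$.
\begin{enumerate}\itemsep0pt
\item Let $P_i:=\sum_{\ell\le i}p^t_\ell$, sample $U^t$ uniformly from $[0,1)$, and set
\[
q_i:=2^{-t}\big(\lfloor2^tP_i+U^t\rfloor-\lfloor2^tP_{i-1}+U^t\rfloor\big)\qquad\text{for each }i\in[n].
\]
\item For $j=t,t-1,\dots,1$: list the bins $i$ for which $2^jq_i$ is odd, and pair them up in increasing order of index. Give each pair $(u,v)$ to $\mathcal B_{j,r}$ with size $2^rw^t$. If it returns the sign $\sigma$, add $\sigma2^{-j}(e_u-e_v)$ to $q$.
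\item Output $a^t:=q$.
\end{enumerate}
\end{framed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that \BW{} has the stated properties.

\emph{The output is valid.} After Step~1, each $q_i$ equals $p_i^t$ rounded down or up to a multiple of $2^{-t}$. The vectors $q$ and $p^t$ have the same sum, since this sum is an integer. Also, $\E[q]=p^t$.

At the start of iteration $j$ of Step~2, the numbers $2^jq_i$ are integers and their sum is even. So an even number of them are odd, and the pairing exists. An entry with $2^jq_i$ odd lies strictly between $0$ and $1$, and the update moves it to an adjacent multiple of $2^{-(j-1)}$. Hence all entries stay in $[0,1]$, zero entries stay zero, and the sum is preserved. At the end, $q$ is a valid decision.

\emph{Each copy faces an oblivious adversary.} Fix a round $t$ and a copy $\mathcal B_{j,r}$. By downward induction on $j$, its input during the first $t$ rounds is determined by the adversary's input, by $U^1,\dots,U^t$, and by the randomness of the copies $\mathcal B_{j',r'}$ with $j'>j$. All of these are independent of the randomness of $\mathcal B_{j,r}$. After conditioning on them, Proposition~\ref{pro:conditions} and Theorem~\ref{thm:orientation} apply to $\mathcal B_{j,r}$.

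In particular, every update in Step~2 has expectation zero, and so $\E[a^t]=p^t$. Further, let $y^{(j,r)}$ be the state of $\mathcal B_{j,r}$ at the end of round $t$. Then for every bin $i$,
\begin{equation}\label{eq:copies}
\E\Big[\exp\big((|y_i^{(j,r)}|/250)^3\big)\Big]\le2
\qquad\text{and}\qquad|y_i^{(j,r)}|\le22(n+1).
\end{equation}

\emph{Combining the copies.} An update by $\mathcal B_{j,r}$ changes $w^tq$ by exactly $2^{-j-r}$ times the change in the state of that copy. Step~1 of round $s$ changes each coordinate by at most $2^{-s}$, and these errors sum to at most $1$. Therefore
\[
|y_i^t|\le1+\sum_{j\ge1,\,r\ge0}2^{-j-r}\,|y_i^{(j,r)}|,
\qquad\text{where}\qquad\sum_{j\ge1,\,r\ge0}2^{-j-r}=2 .
\]
With~\eqref{eq:copies}, this gives $|y_i^t|\le44(n+1)+1$. It also gives
\[
\frac{|y_i^t|}{502}\le\frac{2}{502}\cdot\frac12+\sum_{j\ge1,\,r\ge0}\frac{250\cdot2^{-j-r}}{502}\cdot\frac{|y_i^{(j,r)}|}{250}.
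\]
The right side is a convex combination, and $a\mapsto e^{a^3}$ is convex and increasing on $[0,\infty)$. Jensen's inequality, \eqref{eq:copies} and $e^{1/8}<2$ now yield $\E[\exp((|y_i^t|/502)^3)]\le2$.
\end{proof}

\subsection{The Carpool Problem and Online Rounding}

\begin{cor}\label{cor:upper}
Consider \BW{} on any fixed input in the \textsc{Shares} setting, and let $\delta\in(0,1)$.
\begin{enumerate}\itemsep0pt
\item[(i)] For every round $t$,
\[
\E[\Gap(t)]\le\kappa(\log2n)^{1/3}
\qquad\text{and}\qquad
\Pr\big[\Gap(t)>\kappa(\log(2n/\delta))^{1/3}\big]\le\delta .
\]
\item[(ii)] If every $p^t$ has at most $d$ nonzero entries, then the same two bounds hold for $\max_{t\le T}\Gap(t)$, with $dT$ in place of $n$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $M$ be the maximum of $|y_i^t|$ over at most $N$ fixed pairs $(i,t)$. Theorem~\ref{thm:main} gives $\E[\exp((M/\kappa)^3)]\le2N$. By Jensen's inequality, $\E[M]\le\kappa(\log2N)^{1/3}$. By Markov's inequality, $M>\kappa(\log(2N/\delta))^{1/3}$ has probability at most $\delta$.

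For (i), take $N=n$. For (ii), note that $y_i^t$ can differ from $y_i^{t-1}$ only if $p_i^t>0$. So it suffices to consider the at most $dT$ pairs $(i,t)$ with $t\le T$ and $p_i^t>0$.
\end{proof}

\begin{rem}\label{rem:fractional}
Consider any online algorithm that splits each ball fractionally among the bins allowed for it, for example in graphical allocation or in scheduling with restricted assignments. Run it on its own fractional loads, and pass its decisions to \BW{} as shares. These shares do not depend on the choices of \BW{}, so Corollary~\ref{cor:upper} applies. Every ball then goes, undivided, to an allowed bin. The additive error in the loads does not depend on how large they are.
\end{rem}

\subsection{Signed Vectors with Two Nonzero Entries}

\begin{cor}\label{cor:signed}
Let $g^1,g^2,\dots$ be a fixed sequence of vectors of the form $w\cdot(\epsilon e_u+\epsilon'e_v)$, where $u\ne v$, $\epsilon,\epsilon'\in\{-1,1\}$ and $w\in(0,1]$. Signs $\sigma_1,\sigma_2,\dots$ can be chosen online so that, for every $T\ge1$,
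\[
\E\Big[\max_{t\le T}\Big\|\sum_{s\le t}\sigma_sg^s\Big\|_\infty\Big]\le4\kappa(\log4T)^{1/3}.
\]
\end{cor}

\begin{proof}
Create two bins $(i,+1)$ and $(i,-1)$ for each coordinate $i$. For the vector $w(\epsilon e_u+\epsilon'e_v)$, offer a ball of weight $w$ to the bins $(u,\epsilon)$ and $(v,-\epsilon')$ with equal shares. Choose $\sigma=+1$ if it goes to the first bin, and $\sigma=-1$ otherwise. Coordinate $i$ of the signed sum then equals $2(y^t_{(i,+1)}-y^t_{(i,-1)})$. The claim follows from Corollary~\ref{cor:upper}(ii) with $d=2$.
\end{proof}

The two nonzero entries must have equal magnitude here. Without this assumption, the $\Omega(\sqrt{\log T})$ lower bound of~\cite{KRR24} in dimension two applies.

\section{Lower Bounds}\label{sec:lower}

The idea in this section is due to Ajtai et al.~\cite{AANRSW98}: an oblivious adversary imitates an adaptive one by guessing the decisions of the process. We include the short proof so that every range of parameters is covered.

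\begin{lem}\label{lem:lower}
Consider any randomized online process in the \textsc{Pairs} setting with unit weights. Let $z,M\ge1$ be integers.
\begin{enumerate}\itemsep0pt
\item[(i)] If $n\ge2z$, there is an input of length at most $z^3$ after which the gap is at least $z/2$ with probability at least $2^{-z^3}$.
\item[(ii)] If $n\ge2zM2^{z^3}$, there is an input after which the gap is at least $z/2$ with probability at least $1-e^{-M}$.
\item[(iii)] If $n\ge2z$, there is an input of length at most $Mz^38^{z^3}$ during which the gap reaches $z/2$ with probability at least $1-e^{-M}$.
\end{enumerate}
\end{lem}

\begin{proof}
We describe a random input that is independent of the process. Averaging over it gives a fixed input. Note that $2y^t$ is an integer vector.

A \emph{trial} uses a set of $2z$ bins and a guess $g\in\{-z+1,\dots,z-1\}^{2z}$ for the values of $2y$ on these bins. There are only $2z-1$ possible values, so $g_u=g_v$ for some $u\ne v$. The adversary offers this pair, guesses the decision with a fair coin, and adds $\pm(e_u-e_v)$ to $g$ accordingly. It repeats this until $\|g\|_\infty=z$.

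Each step increases $\|g\|_2^2$ by exactly $2$, and $\|g\|_2^2\le2z(z-1)^2$ before the last step. So a trial has at most $z(z-1)^2+1\le z^3$ steps. If the initial guess is correct, then all later guesses are correct with probability at least $2^{-z^3}$, whatever happened before the trial. In that case the trial ends with a bin satisfying $|y_i|=z/2$.

For (i), run one trial with initial guess $g=0$. For (ii), run $M2^{z^3}$ such trials on disjoint sets of bins. They all fail with probability at most $(1-2^{-z^3})^{M2^{z^3}}\le e^{-M}$.

For (iii), run $M8^{z^3}$ trials on the same $2z$ bins, each with an independent, uniformly random initial guess. If the gap has not yet reached $z/2$, then the initial guess is correct with probability at least $(2z)^{-2z}\ge4^{-z^3}$. So each trial then succeeds with conditional probability at least $8^{-z^3}$, and the claim follows as before.
\end{proof}

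Part (i) shows that the power $3$ in Theorem~\ref{thm:main} cannot be increased. Parts (ii) and (iii) give the following.

\begin{cor}\label{cor:tight}
Let $n,T\ge2$. Below, the infimum is over randomized online processes and the supremum is over fixed inputs.
\begin{enumerate}\itemsep0pt
\item[(i)] For edge orientation, for the carpool problem, and in the \textsc{Pairs} and \textsc{Shares} settings,
\[
\inf\ \sup\ \sup_{t\ge0}\ \E[\Gap(t)]=\Theta\big((\log n)^{1/3}\big).
\]
\item[(ii)] For edge orientation and in the \textsc{Pairs} setting,
\[
\inf\ \sup\ \E\Big[\max_{t\le T}\Gap(t)\Big]=\Theta\big(\min\{n,(\log T)^{1/3}\}\big).
\]
\end{enumerate}
\end{cor}

\begin{proof}
The upper bounds follow from Corollary~\ref{cor:upper} and the deterministic bound in Theorem~\ref{thm:main}.

Edge orientation is a special case of every listed setting, so it suffices to prove the lower bounds for it. Apply Lemma~\ref{lem:lower} with $M=1$. For (i), take the largest $z$ with $2z2^{z^3}\le n$. For (ii), take the largest $z$ with $2z\le n$ and $z^38^{z^3}\le T$. If no such $z\ge1$ exists, then the claimed lower bound is a constant, and the first ball already creates a gap of $1/2$.
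\end{proof}

\section{Conclusions}\label{sec:conclusion}

We determined the optimal gap, up to a constant factor, for randomized two-choice allocation with adversarial pairs and weights, and for the carpool problem. The upper bound comes from a drift theorem which shows that a subgaussian process with compulsory greedy moves has cubic tails.

The main open problem is to attain this bound in polynomial time. By Theorem~\ref{thm:drift}, it would be enough to find an efficient process satisfying Conditions \COne{} and \CTwo{} with constant parameters. We do not know whether a rule that looks only at the two offered bins can do this. A second problem is to find the optimal online discrepancy for $\{0,\pm1\}$-vectors with at most $d$ nonzero entries, for a fixed $d\ge3$. Over $T$ steps, its exponent in $\log T$ lies between $1/3$ and $1/2$, and Lemma~\ref{lem:key} does not extend directly to this case.

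\end{document}
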